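\documentclass[11pt]{amsproc}

\usepackage{amsmath, amsthm, amssymb, amsfonts}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\afr{{\mathfrak a}}
\def\bfr{{\mathfrak b}}
\def\cfr{{\mathfrak c}}
\def\jfr{{\mathfrak j}}
\def\mfr{{\mathfrak m}}
\def\Xbf{{\mathbf X}}
\def\Ncal{{\mathcal N}}
\def\Ocal{{\mathcal O}}
\def\Vcal{{\mathcal V}}
\def\ord{\mathrm{ord}}
\def\ini{\mathrm{in}}
\def\Val{\mathrm{Val}}
\def\QM{\mathrm{QM}}
\def\Spec{\mathrm{Spec}}
\def\supp{\mathrm{supp}}

\theoremstyle{plain}
\newtheorem*{BRT}{Birkhoff Recurrence Theorem}
\newtheorem*{ADJ}{Adjunction Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\title[Singularities of ramification divisors]{On the singularities of ramification divisors of polarized endomorphisms}
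\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Given a $q$-polarized endomorphism $f$ of a normal complex projective variety $X$, we show that for some $n\geq1$ the ramification divisor of $f^n$, divided by $q^n-1$, is a log canonical boundary on $X$. This proves a conjecture of Gongyo in every dimension, and without its smoothness hypothesis. The proof combines recurrence on compact subsets of a Berkovich space with inversion of adjunction.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $d$, and let $f:X\to X$ be a {\em $q$-polarized} endomorphism, meaning that $f^*H\sim qH$ for an ample divisor $H$ and an integer $q\geq2$. Write $R_{f^n}$ for the ramification divisor of the $n$-th iterate, so that $K_X\sim f^{n*}K_X+R_{f^n}$. The degrees of these divisors grow at most like $q^n$, and we ask how singular they can become.

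The model case is the power map of $\PP^d$, for which $R_{f^n}/(q^n-1)$ is the union of the coordinate hyperplanes. One expects that in the long run no endomorphism does worse. Precisely, Gongyo conjectured that if $X$ is smooth, then $(X,R_{f^n}/(q^n-1))$ is log canonical for some $n\geq1$; see \cite{Men} Conj.~1.3 and \cite{LM} Conj.~1.2. Each of the following theorems contains this conjecture.

\begin{thm}\label{PairThm}
Let $(X,\Delta)$ be a projective log canonical pair, and let $f$ be a $q$-polarized endomorphism of $X$. Put $R_n=R_{f^n}+\Delta-f^{n*}\Delta$, and assume that $R_1\geq0$. Then for some $n\geq1$ the pair $(X,\Delta+\frac{R_n}{q^n-1})$ is log canonical, and $K_X+\Delta+\frac{R_n}{q^n-1}\sim_\QQ0$.
\end{thm}

\begin{thm}\label{NormalThm}
Let $f$ be a $q$-polarized endomorphism of a normal projective variety $X$. Then for some $n\geq1$ we have $K_X+\frac{R_{f^n}}{q^n-1}\sim_\QQ0$, and the pair $(X,\frac{R_{f^n}}{q^n-1})$ is log canonical.
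\end{thm}

All varieties are over $\CC$, and points need not be closed. In a {\em pair} $(X,\Delta)$, the variety $X$ is normal, $\Delta$ is an effective $\QQ$-divisor, and $K_X+\Delta$ is $\QQ$-Cartier. The log discrepancy $A=A_{X,\Delta}$ is viewed as a homogeneous function of divisorial valuations. The pair is {\em log canonical} (lc) if $A\geq0$, and its {\em lc centers} are then the centers of the divisors with $A=0$. Other terminology follows \cite{KM}.

Theorem~\ref{PairThm} is our main result, and the boundary $\Delta$ is needed for its inductive proof even when $X=\PP^d$. Theorem~\ref{NormalThm} follows by lifting an iterate of $f$ to a small modification of $X$.

The key idea comes from Petsche's proof of the weak Dynamical Mordell-Lang theorem \cite{Pet}; see also Gignac \cite{Gig}. Petsche lifts a morphism to a compact Berkovich space over a trivially valued field, finds a recurrent point there, and uses the anti-continuity of the reduction map to obtain a periodic subvariety. We apply this to orbits of valuations along which the ramification stays large. The resulting periodic subvarieties attract at the maximal rate, so there are finitely many of them, and away from them the conjecture holds with room to spare. Over such a subvariety we then construct a totally invariant divisor. Extracting it turns the subvariety into an lc center, where adjunction lowers the dimension.

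Surface cases of the conjecture were treated by Meng \cite{Men} and Chang-Zhang \cite{CZ}. Luo-Meng \cite{LM} settled the case of $\PP^2$, which completed the proof for smooth surfaces, and obtained partial results for $\PP^d$. To our knowledge the conjecture was open for $\PP^3$. A related conjecture of Broustet-Gongyo \cite{BG} asks only for {\em some} log Calabi-Yau boundary on $X$. Yoshikawa \cite{Y3} recently constructed one whenever $X$ is $\QQ$-Gorenstein or of klt type, even for int-amplified maps. Theorem~\ref{NormalThm} also supplies such a boundary, but its point is that the ramification divisor itself will serve.

Several other ingredients have precedents. Fixed valuations were brought into dynamics by Favre-Jonsson \cite{FJ}. The link between total invariance and log canonicity is due to Broustet-H\"oring \cite{BH}, and pairs with $R_1\geq0$ were studied by Yoshikawa \cite{Y1}. The length estimate in Proposition~\ref{Compare} adapts a familiar argument on volumes of valuations; compare Li-Xu \cite{LX}.

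\begin{ex}
Let $f=[P(x,y):Q(x,y):z^q]$ on $\PP^2$, where $P$ and $Q$ are coprime forms of degree $q$. For every $n$, the divisor $R_{f^n}/(q^n-1)$ has coefficient $1$ along $z=0$ and multiplicity $2$ at $[0:0:1]$. So the constant $1/(q^n-1)$ cannot be increased, and the extremal divisor may appear only after a blow-up.
\end{ex}

\section{Some facts from topological dynamics and birational geometry}\label{FactsSect}

A point $w$ is {\em recurrent} for a continuous self-map $F$ if every neighborhood of $w$ contains $F^nw$ for infinitely many $n$. Every point of a minimal compact invariant set is recurrent, which gives the following theorem (\cite{Fur} Ch.~1). It takes the place of the Poincar\'e recurrence used in \cite{Pet}, and requires no metrizability.

\begin{BRT}
A continuous self-map of a nonempty compact Hausdorff space has a recurrent point.
\end{BRT}

Let $(X,\Delta)$ be a projective pair which is lc at the generic point of an lc center $W$, and let $\nu:V\to W$ be the normalization. Given a prime divisor $S$ over $X$ with center $W$ and $A(S)=0$, take a log resolution $Y$ containing $S$, with crepant pullback $\Delta_Y$, and put $\Delta_S=(\Delta_Y-S)|_S$. For a divisorial valuation $u$ of $\CC(V)$ define
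\begin{equation}\label{AVDef}
A_V(u)=\inf A_{S,\Delta_S}(u'),
\end{equation}
the infimum taken over all such $S$ and all divisorial valuations $u'$ of $\CC(S)$ extending $u$. The next result is due to Fujino-Hashizume (\cite{FH} Thm.~1.2 and Def.~1.3).

\begin{ADJ}
There are a resolution $p:V'\to V$ and $\QQ$-divisors $B$ and $M$ on $V'$ such that $A_V=A_{V',B}$, $p_*B\geq0$, $M$ is nef, and $K_{V'}+B+M\sim_\QQ p^*\nu^*(K_X+\Delta)$. The pair $(X,\Delta)$ is lc near $W$ if and only if $A_V\geq0$.
\end{ADJ}

We also need two known consequences of the minimal model program.

\begin{prop}\label{FinGen}
Let $(X,\Gamma)$ be a quasi-projective lc pair, let $E$ be a prime divisor over $X$ with $A_{X,\Gamma}(E)<1$, and let $\afr_m\subseteq\Ocal_X$ be the ideal defined by $\ord_E\geq m$. If $m$ is sufficiently divisible, then $\afr_{km}=\afr_m^k$ for all $k\geq1$.
\end{prop}
\begin{proof}
Take a crepant $\QQ$-factorial dlt model $(X',\Gamma')$ with $\Gamma'\geq0$ on which $E$ appears (\cite{Kol} \S1.4). The coefficient of $E$ is positive, and $K_{X'}+\Gamma'\sim_\QQ0$ over $X$. By \cite{Bir} Thm.~1.1, the pair $(X',\Gamma'-\epsilon E)$ therefore has a good minimal model over $X$ for small rational $\epsilon>0$. So the relative section algebra of a multiple of $-E$ is finitely generated.
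\end{proof}

\begin{prop}\label{FixedPoint}
Let $\eta$ be a non-generic point of a klt pair $(X,\Delta)$, and take a log resolution of the pair and of the ideal of $Z=\overline{\{\eta\}}$. Then every continuous self-map of the dual complex of the fiber over $\eta$ has a fixed point.
\end{prop}
\begin{proof}
If $\eta$ is closed, the complex is contractible (\cite{dFKX} Thm.~2). In general, shrink $X$ so that $Z$ is smooth and all strata of its preimage are smooth over $Z$. Cutting with $\dim Z$ general hyperplanes shows that the dual complex over a general closed point of $Z$ is contractible. Our complex is its quotient by a finite monodromy group, so it is $\QQ$-acyclic. The Lefschetz fixed point theorem applies.
\end{proof}

\section{Recurrence in the space of valuations}\label{ValSect}

In this section and the next, $(X,\Delta)$ and $f$ are as in Theorem~\ref{PairThm}. Put $R=R_1$. This divisor is $\QQ$-Cartier, and $R_n=\sum_{j<n}f^{j*}R$. Let $N$ be the union of the lc centers, and let $U=X\setminus N$. The map $f$ is finite, and has degree $q^{\dim Z}$ on each invariant subvariety $Z$. We write $\phi$ for pullback by $f$ on $\CC(X)$.

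Let $\Val$ be the set of real valuations of $\CC(X)$ which are trivial on $\CC$, with the topology of pointwise convergence. It is a subspace of the Berkovich space of $X$ over the trivially valued field $\CC$. The reduction map $\pi:\Val\to X$ sends a valuation to its center. It is anti-continuous, because $v\mapsto v(\afr)$ is continuous for each nonzero ideal sheaf $\afr$. Define
\begin{equation*}
f_*v=v\circ\phi, \qquad Fv=q^{-1}f_*v.
\end{equation*}
Then $F$ is continuous and surjective, and $\pi\circ F=f\circ\pi$. Passing to a Galois closure shows that $F$ is also open.

We use the following standard facts (\cite{JM} \S\S3--5, \cite{BFFU}).
\begin{itemize}
\item[(i)] Taking lower limits along divisorial valuations extends $A$ to a homogeneous, lower semicontinuous function $\Val\to[0,+\infty]$.
\item[(ii)] A simple normal crossing divisor $D$ on a resolution $Y$ defines a cone complex $\QM(Y,D)$ of monomial valuations, and a continuous retraction $r:\Val\to\QM(Y,D)$. We have $r(v)\leq v$ on the local ring of the center of $v$ in $Y$, with equality on the components of $D$. If $D$ contains the exceptional divisors and the transform of $\Delta$, then $A$ is linear on each cone, and $A(r(v))\leq A(v)$ with equality only when $v=r(v)$.
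\item[(iii)] If $v$ has center $\xi$ on a smooth model $Y$, then $v\leq A_Y(v)\,\ord_\xi$ on $\Ocal_{Y,\xi}$. Hence by Izumi's theorem \cite{Ree}, if $A(v)<\infty$ and $\pi(v)=\eta$, then $v\leq C_v\,\ord_\eta$ on $\Ocal_{X,\eta}$ for some constant $C_v$. Here $\ord_\eta$ is the $\mfr_\eta$-adic order.
\end{itemize}
The ramification formula reads
\begin{equation}\label{Ram}
q^nA(F^nv)=A(v)+v(R_n).
\end{equation}
It holds for divisorial $v$ by the proof of \cite{KM} Prop.~5.20. It extends to all $v$ by (i), since $F$ is continuous and open.

\begin{rem}\label{GoodRemark}
By $(\ref{Ram})$, the log discrepancy of $(X,\Delta+\frac{R_n}{q^n-1})$ at a divisorial $v$ is $\frac{q^n}{q^n-1}(A(v)-A(F^nv))$. So this pair is lc if and only if $A\circ F^n\leq A$. In particular, if it is lc for $n$, then it is lc for every multiple of $n$.
\end{rem}

\begin{prop}\label{Centers}
The operation $W\mapsto f^{-1}(W)$ permutes the lc centers, and no lc center lies in $\supp(R)$. In particular $f^{-1}(U)=U$.
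\end{prop}
\begin{proof}
Let $v$ be divisorial with $A(v)=0$ and center $W$. Since $X$ is normal, each component of $f^{-1}(W)$ dominates $W$ and is the center of some $u$ with $Fu=v$. By $(\ref{Ram})$ we have $A(u)=u(R)=0$. So each component is an lc center not contained in $\supp(R)$. There are finitely many lc centers, and the result follows by counting.
\end{proof}

Put $T(v)=\sup\{v(D)/m\mid m\geq1,\ D\in|mH|\}$. This is positive when $v$ is nontrivial, and $T(Fv)\leq T(v)$ because $f^*H\sim qH$.

\begin{prop}\label{Compact}
There is a constant $C_1$ such that $T(v)\leq C_1A(v)$ and $A(F^nv)\leq C_1A(v)$ whenever $\pi(v)\in U$ and $n\geq0$. For each open $\Omega\subseteq U$ and each $C>0$, the set $\{v\mid\pi(v)\in\Omega,\ A(v)\leq C\}$ is compact.
\end{prop}
\begin{proof}
Fix a log resolution $Y$. The pair is klt on $U$, so $A\geq\epsilon A_Y$ on $\pi^{-1}(U)$ for some $\epsilon>0$. The pullback of a member of $|mH|$ has multiplicity $O(m)$ at every point of $Y$, so (iii) gives the first inequality. The second follows from $(\ref{Ram})$ and
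\begin{equation*}
v(R_n)=\sum_{j<n}q^j(F^jv)(R)=O(q^nT(v)).
\end{equation*}
The set in question is closed in $\RR^{\CC(X)^\times}$, by (i) and anti-continuity. The bound on $T$ bounds each coordinate, so the set is compact.
\end{proof}

Call a non-generic point $\eta\in X$ {\em exceptional} if there is an $\epsilon>0$ such that
\begin{equation}\label{ExcDef}
f^n(\eta)=\eta \quad\text{and}\quad \ord_\eta(\phi^n\mfr_\eta)\geq\epsilon q^n \quad\text{for infinitely many } n.
\end{equation}
The order in $(\ref{ExcDef})$ is nondecreasing along multiples of the period, so all iterates of $f$ have the same exceptional points.

\begin{prop}\label{ExcFinite}
There are finitely many exceptional points, and the closure of each is totally invariant under an iterate of $f$.
\end{prop}
\begin{proof}
Let $\eta$ be exceptional of codimension $c$. We may assume that $f(\eta)=\eta$. The completion of $\Ocal_{X,\eta}$ is a domain, and is finite over itself via $\phi$, say of rank $\rho$. We have $\rho\leq q^d$, with equality only if $f^{-1}(\eta)=\{\eta\}$. The residue degree is $q^{d-c}$, so Hilbert-Samuel multiplicities satisfy
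\begin{equation*}
\rho^ne(\mfr_\eta)=q^{n(d-c)}e(\phi^n\mfr_\eta)\geq\epsilon^cq^{nd}e(\mfr_\eta)
\end{equation*}
for infinitely many $n$. Hence $\rho=q^d$, and $\overline{\{\eta\}}$ is totally invariant. A polarized endomorphism has only finitely many $f^{-1}$-periodic subvarieties (\cite{MZ2} \S3).
\end{proof}

Replacing $f$ by an iterate, we assume from now on that every lc center, and the closure of every exceptional point, is totally invariant. Let $\Omega$ be the complement of all these subvarieties, so that $f^{-1}(\Omega)=\Omega$.

\begin{prop}\label{Decay}
Let $\epsilon>0$. For all sufficiently large $n$, we have $A(F^nv)\leq\epsilon A(v)$ for every $v$ with $\pi(v)\in\Omega$.
\end{prop}
\begin{proof}
Suppose not. Then for arbitrarily large $n$ there is a $v\in\pi^{-1}(\Omega)$ with $A(v)=1$ and $A(F^nv)>\epsilon$. By Proposition~\ref{Compact}, $A(F^jv)\leq C_1$ for all $j$, and $A(F^jv)\geq\epsilon/C_1$ for $j\leq n$. Fix $l$ with $q^l\epsilon/C_1\geq C_1+1$. Then $(\ref{Ram})$ gives $(F^jv)(R_l)\geq1$ for $j\leq n-l$. Therefore the nested compact sets
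\begin{equation*}
\Xbf_k=\{v\in\pi^{-1}(\Omega)\mid A(F^jv)\leq C_1\text{ for all }j,\ (F^jv)(R_l)\geq1\text{ for }j\leq k\}
\end{equation*}
are nonempty. Their intersection is nonempty, compact, and mapped into itself by $F$, so it contains a recurrent point $w$.

Since $w(R_l)\geq1$, the center $\eta=\pi(w)$ is not generic. Let $I$ be the ideal of $\overline{\{\eta\}}$. The open neighborhood $\{u\mid u(I)>w(I)/2\}$ of $w$ contains $F^nw$ for infinitely many $n$. For these $n$ we have $f^n(\eta)\in\overline{\{\eta\}}$, hence $f^n(\eta)=\eta$ since $f$ is finite, and $w(\phi^n\mfr_\eta)>q^nw(I)/2$. By (iii), $\eta$ is exceptional. This contradicts $\eta\in\Omega$.
\end{proof}

\section{The invariant divisor over an exceptional point}\label{DivSect}

Let $\eta\in U$ be an exceptional point which is not a specialization of another exceptional point. Then all proper generizations of $\eta$ lie in $\Omega$. Let $(\Ocal,\mfr)$ be the local ring of $\eta$, of dimension $c$, and put
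\begin{equation*}
\Vcal=\{v\in\Val\mid\pi(v)=\eta,\ A(v)<\infty\}.
\end{equation*}
Then $F^{-1}(\Vcal)=\Vcal$. We write $u\geq v$ when this inequality holds on $\Ocal$. The map $F$ preserves this order.

\begin{prop}\label{Compare}
Let $v\in\Vcal$ satisfy $Fv\geq v$.
\begin{itemize}
\item[{\sc (A)}] If $u\in\Vcal$ and $Fu\geq v$, then $u\geq v$.
\item[{\sc (B)}] $F^{-1}(v)=\{v\}$.
\end{itemize}
\end{prop}
\begin{proof}
Put $\afr_t(v)=\{a\in\Ocal\mid v(a)\geq t\}$, and let $\ell(t)$ be its colength. Suppose that $Fu\geq v$, but $u(a)<v(a)$ for some $a\in\Ocal$. With $k=\lceil t/v(a)\rceil$, multiplication by $a^k$ embeds $\Ocal/\afr_{t-ku(a)}(u)$ in $\afr_t(v)/(\afr_t(v)\cap\afr_t(u))$. By (iii), there is a $\delta>0$ such that $\afr_t(v)\cap\afr_t(u)$ has colength at least $\ell(t)+\delta t^c$ for large $t$.

On the other hand, the hypotheses give
\begin{equation*}
\phi(\afr_t(v))\Ocal\subseteq\afr_{qt}(v)\cap\afr_{qt}(u).
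\end{equation*}
Via $\phi$, the ring $\Ocal$ is a finite module over itself, containing a free submodule of rank $q^d$ with torsion quotient. The residue degree is $q^{d-c}$, and $\afr_t(v)\supseteq\mfr^{\lceil t/v(\mfr)\rceil}$. So the ideal on the left has colength at most $q^c\ell(t)+O(t^{c-1})$. Thus $h(t)=\ell(t)/t^c$ satisfies $h(qt)\leq h(t)-\delta/2$ for all large $t$. This contradicts $h\geq0$, and proves (A).

Now let $Fu=v$; such a $u$ exists. By (A) we have $u\geq v$, so $v=Fu\geq Fv\geq v$. Hence $Fu=Fv=v$. Every $g\in\CC(X)^\times$ has the form $a/\phi(b)$ with $a,b\in\Ocal$, so $u(g)\geq v(g)$. Applying this to $1/g$ gives $u=v$.
\end{proof}

\begin{prop}\label{Divisor}
After replacing $f$ by an iterate, there is a prime divisor $E$ over $X$ with center $\eta$ such that $F^{-1}(\ord_E)=\{\ord_E\}$.
\end{prop}
\begin{proof}
\underline{Step 1, a fixed valuation:} By $(\ref{ExcDef})$, $(\ref{Ram})$, and Proposition~\ref{Decay}, after iterating we may assume that there is a $\lambda_0\geq4$ with $\ord_\eta(\phi\mfr)\geq\lambda_0$, and with $v(R)\leq\frac{\lambda_0}{2}A(v)$ on $\pi^{-1}(\Omega)$. Then for some constant $C_2$,
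\begin{equation}\label{LocalBound}
u(R)\leq\tfrac{\lambda_0}{2}A(u)+C_2u(\mfr)\qquad\text{for all }u\in\Vcal.
\end{equation}
Indeed, by (ii) it suffices to check this on the finitely many divisors of a log resolution of $\Delta$, $R$, and $\mfr$ over $\Spec(\Ocal)$. Each of them either is centered in $\Omega$ or is positive on $\mfr$.

Let $Y$ be any log resolution of $\Delta$ and $\mfr$ over $\Spec(\Ocal)$. Let $D_Y$ be its reduced fiber over $\eta$, and let $r_Y$ be the retraction onto $\QM(Y,D_Y)$. We still have $A\circ r_Y\leq A$, since setting some weights to zero does not increase $A$. The dual complex of $D_Y$ is $\{u\in\QM(Y,D_Y)\mid u(\mfr)=1\}$. By Proposition~\ref{FixedPoint}, its self-map $u\mapsto r_Y(f_*u)/u(\phi\mfr)$ has a fixed point $u_Y$. Since $u_Y(\phi\mfr)\geq\lambda_0$, we obtain from $(\ref{Ram})$ and $(\ref{LocalBound})$ that
\begin{equation*}
\lambda_0A(u_Y)\leq A(f_*u_Y)\leq(1+\tfrac{\lambda_0}{2})A(u_Y)+C_2.
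\end{equation*}
So $A(u_Y)\leq C_2$ for every $Y$. By Proposition~\ref{Compact}, a subnet of $(u_Y)$ converges to some $w\in\Vcal$ with $w(\mfr)=1$.

If $\bfr$ is $\mfr$-primary, then $u_Y(\phi\bfr)=u_Y(\phi\mfr)u_Y(\bfr)$ once $\bfr\Ocal_Y$ is invertible. Taking limits, with $\bfr=(a)+\mfr^k$ and $k$ large, gives $f_*w=\lambda w$ for $\lambda=w(\phi\mfr)$. Since $T(Fw)\leq T(w)<\infty$, we have $\lambda\leq q$. Since $\lambda^n=w(\phi^n\mfr)\geq\ord_\eta(\phi^n\mfr)$, condition $(\ref{ExcDef})$ gives $\lambda\geq q$. Thus $Fw=w$.

\medskip

\underline{Step 2, $w$ is quasi-monomial:} Call a tuple $s=(s_1,\dots,s_m)$ in $\Ocal$ a {\em basis} if the initial forms $\ini_w(s_i)$ are a transcendence basis of the graded domain $\mathrm{gr}_w\Ocal$ over $\CC$. A valuation $u\in\Vcal$ agrees with $w$ on $\CC[s]$ exactly when $u(s_i)=w(s_i)$ for all $i$ and the $\ini_u(s_i)$ are algebraically independent. For $0<\epsilon<1$ put
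\begin{equation*}
\Ncal(s,\epsilon)=\{u\in\Vcal\mid u\geq(1-\epsilon)w,\ u=w\text{ on }\CC[s]\}.
\end{equation*}

First, given $a\in\Ocal\setminus\{0\}$, we have $u(a)=w(a)$ on $\Ncal(s,\epsilon)$ when $\epsilon$ is small. To see this, lift a homogeneous algebraic relation for $\ini_w(a)$ to $P=\sum_ic_i(s)a^i$. Here the $c_i$ are weighted homogeneous, $c_0\neq0$, all nonzero terms have the same $w$-value $\gamma$, and $w(P)>\gamma$. For small $\epsilon$ we have $u(P)>\gamma$. If $u(a)\neq w(a)$, the terms would have the distinct $u$-values $\gamma+i(u(a)-w(a))$, giving $u(P)\leq\gamma$.

Second, if $s'$ is another basis, then $\Ncal(s,\epsilon)\subseteq\Ncal(s',\epsilon)$ when $\epsilon$ is small. Take a relation as above for each $s_j$ over $\CC[s']$. By the first observation, $u$ agrees with $w$ on the $s'_i$ and on all coefficients of these relations. So for small $\epsilon$ they remain nontrivial relations in $\mathrm{gr}_u\Ocal$. The $m$ independent elements $\ini_u(s_j)$ are thus algebraic over $\CC[\ini_u(s')]$, and the $\ini_u(s'_i)$ must be independent.

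Fix a basis $s$. Since $Fw=w$, the tuple $\phi(s)$ is also a basis. Choose $\epsilon$ so that $\Ncal=\Ncal(s,\epsilon)$ contains $\Ncal(\phi(s),\epsilon)$, and so that $u(R)=w(R)$ on $\Ncal$. If $Fu\in\Ncal$, then $u=w$ on $\CC[\phi(s)]$, and $u\geq(1-\epsilon)w$ by Proposition~\ref{Compare}. Hence $u\in\Ncal$, and $(\ref{Ram})$ gives
\begin{equation*}
A(u)-A(w)=q\,(A(Fu)-A(w)).
\end{equation*}
Every point of $\Ncal$ has an infinite backward orbit, and $A\geq0$. It follows that $A\geq A(w)$ on $\Ncal$.

Let $\cfr_t$ be the valuation ideals of $w$ on a resolution $Y_0$, and let $\jfr_k$ be their asymptotic multiplier ideal of exponent $k$. Then $\cfr_{kl}\subseteq\jfr_k^l$ for all $l$, and $w(\jfr_k)\geq k-A_{Y_0}(w)$ (\cite{ELS}, \cite{JM}). Take $k\geq A_{Y_0}(w)/\epsilon$. Let $u=r(w)$ be the retraction of $w$ on a log resolution over $Y_0$ of $\Delta$, $\mfr$, $\jfr_k$, and the $s_i$. Then $u\in\Vcal$ and $u(\jfr_k)\geq(1-\epsilon)k$, so applying $\cfr_{kl}\subseteq\jfr_k^l$ to high powers of any $a\in\Ocal$ gives $u\geq(1-\epsilon)w$. Also $u\leq w$ and $u(s_i)=w(s_i)$, which forces $u=w$ on $\CC[s]$ because $w$ is monomial there. So $u\in\Ncal$ and $A(u)\geq A(w)$. By (ii), $w=u$.

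\medskip

\underline{Step 3, a divisorial fixed point:} By \cite{JM} Lemma~3.6, we may write $w=v_\alpha$, the monomial valuation in regular parameters $y_1,\dots,y_r$ at a point $\zeta$ of a smooth model, with positive weights $\alpha_i$ linearly independent over $\QQ$. For each $g\in\CC(X)^\times$ there is an $m_g\in\ZZ^r$ with $v_\beta(g)=\langle\beta,m_g\rangle$ for all $\beta$ near $\alpha$. Since $Fw=w$ and the $\alpha_i$ are independent, $m_{\phi g}=qm_g$. So $Fv_\beta$ and $v_\beta$ agree on any given finite set of functions when $\beta$ is close to $\alpha$.

Let $\Spec(B)$ be a neighborhood of $\zeta$, lying over an affine neighborhood of $\eta$, on which the $y_i$ generate the ideal of the smooth subvariety $\overline{\{\zeta\}}$. For $\beta$ near $\alpha$, the valuation $Fv_\beta$ is nonnegative on generators of $B$ and takes the value $\beta_i$ on $y_i$. The valuation ideals of $v_\beta$ in $B$ are generated by monomials, so $Fv_\beta\geq v_\beta$ on $B$. Both valuations have center $\eta$ on $X$, so the inequality holds on $\Ocal$. Choose $\beta$ rational and apply Proposition~\ref{Compare} (B).
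\end{proof}

\section{The Proofs of Theorems \ref{PairThm} and \ref{NormalThm}}

\begin{proof}[Proof of Theorem~\ref{PairThm}]
We first show that $A\circ F^n\leq A$ for some $n$. We use induction on $d$, the case $d=0$ being trivial, and for fixed $d$ we use induction on the number of exceptional points in $U$. We may replace $f$ by an iterate, and we keep the assumptions of \S\ref{ValSect}.

\medskip

{\em Claim 1: For all sufficiently divisible $n$, the pair $(X,\Delta+\frac{R_n}{q^n-1})$ is lc near $N$.}

\medskip

{\em Claim 2: Suppose that $U$ contains an exceptional point. After iteration, $f$ lifts to a birational model $(X',\Delta')$ satisfying the hypotheses of Theorem~\ref{PairThm}, with fewer exceptional points in its klt locus, and with $A-A_{X',\Delta'}$ invariant under $F$.}

\medskip

We finish the proof assuming these claims. If $U$ contains an exceptional point, then Claim 2 and the induction hypothesis give $A\circ F^n\leq A$. Otherwise $\Omega=U$. For large divisible $n$, the inequality then holds on $\pi^{-1}(U)$ by Proposition~\ref{Decay}, and on $\pi^{-1}(N)$ by Claim 1. By Remark~\ref{GoodRemark}, we may now assume that the pair in Theorem~\ref{PairThm} is lc for every $n$.

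Put $L=K_X+\Delta$ and $\sigma=q^{-1}f^*$. Then
\begin{equation*}
L_1:=K_X+\Delta+\tfrac{R}{q-1}\sim_\QQ\tfrac{q}{q-1}(L-\sigma L).
\end{equation*}
On $N^1(X)_\RR$, the map $\sigma$ is an automorphism of the nef cone fixing $H$. So the group it generates has compact closure $G$, which is connected after a further iteration. Suppose that $L_1$ is not nef. By the cone theorem for lc pairs (\cite{Fuj} Thm.~1.1), there is an $L_1$-negative extremal ray $\RR_{\geq0}z$, and there are at most countably many such rays. The $G$-orbit of this ray is a connected manifold of extremal rays, and negativity is an open condition, so the orbit is a point. Since $G$ fixes $H$, it fixes $z$. Then $L_1\cdot z=0$, a contradiction.

Thus $L_1$ is nef. The projection formula gives $L_1\cdot H^{d-1}=0$, so $L_1\equiv0$. A numerically trivial log canonical divisor of a projective lc pair is torsion \cite{Gon}, so $L_1\sim_\QQ0$.

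\medskip

{\em Proof of Claim 1:} Let $W$ be an lc center, of dimension $k$. By Proposition~\ref{Centers}, no $R_n$ contains $W$, so we may assume $k\geq1$. In the notation of the Adjunction Theorem, $f$ induces a $q$-polarized endomorphism $g$ of $V$.

Let $S$ be as in $(\ref{AVDef})$. Since $\ord_S(R)=0$, the map $f$ sends $S$ to a divisor $S'$ of the same kind, by a generically finite map $h$ compatible with $g$. Residues of logarithmic pluricanonical forms commute with pullback up to a constant. Hence $K_S+\Delta_S-R|_S=h^*(K_{S'}+\Delta_{S'})$ on suitable models, that is, $A_{S',\Delta_{S'}}(h_*u')=A_{S,\Delta_S}(u')+u'(R|_S)$. Taking infima gives
\begin{equation}\label{AdjIneq}
A_V(u)+u(\nu^*R)-A_V(g_*u)\geq0.
\end{equation}

Choose a smooth model $V''$ with morphisms $p',g':V''\to V'$ lifting the identity and $g$. The left side of $(\ref{AdjIneq})$ equals $u(D)$ for an effective $\QQ$-divisor $D$ on $V''$. Since $R\sim_\QQ L-f^*L$, we have $D\sim_\QQ p'^*M-g'^*M$. Writing $H$ also for its pullbacks,
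\begin{equation*}
0\leq D\cdot H^{k-1}=(1-q)\,M\cdot H^{k-1}.
\end{equation*}
As $M$ is nef and $H$ is nef and big, this forces $M\equiv0$. Hence $D=0$ and $g'^*M\sim_\QQ p'^*M$. On holomorphic $1$-forms of $V'$, pullback by $g$ multiplies the positive definite form $\int i\omega\wedge\overline\omega\wedge c_1(H)^{k-1}$ by $q$. So $g^*-1$ is an isogeny of $\mathrm{Pic}^0(V')$, and therefore $M\sim_\QQ0$.

It follows that $A_V$ is the log discrepancy of the lc pair $(V,p_*B)$. Equality in $(\ref{AdjIneq})$ says that the divisor $R_1$ of this pair and $g$ is $\nu^*R\geq0$. By induction on the dimension, $A_V(u)\geq u(\nu^*R_n)/(q^n-1)$ for all $u$ and all sufficiently divisible $n$. Adding $R_n/(q^n-1)$ to $\Delta$ lowers $(\ref{AVDef})$ by exactly this amount. The last assertion of the Adjunction Theorem now proves the claim.

\medskip

{\em Proof of Claim 2:} Choose $\eta$ as in \S\ref{DivSect}, and put $Z=\overline{\{\eta\}}$. After iteration, Claim 1 holds with $n=1$, and Proposition~\ref{Divisor} provides a divisor $E$. Let $\afr_m\subseteq\Ocal_X$ be its valuation ideals, and put
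\begin{equation*}
a_E=A(\ord_E)>0,\qquad\chi(u)=\inf_m u(\afr_m)/m\quad\text{for }u\in\Val.
\end{equation*}
By $(\ref{Ram})$ we have $\ord_E(R)=(q-1)a_E$, and hence
\begin{equation}\label{RChi}
u(R)\geq(q-1)a_E\,\chi(u).
\end{equation}

We show that $\chi\circ F=\chi$. Both sides vanish unless $\pi(u)\in Z$, and $\phi\afr_m\subseteq\afr_{qm}$ gives $\chi(Fu)\geq\chi(u)$. Conversely, let $X_0$ be an affine neighborhood of $\pi(Fu)$, and let $a$ be a section of $\afr_m$ on $f^{-1}(X_0)$. Its minimal polynomial over $\phi(\CC(X))$ has the form $t^k+\sum_i\phi(b_i)t^{k-i}$ with $b_i\in\Ocal(X_0)$. Since $\ord_E$ is the only extension of its restriction to $\phi(\CC(X))$, we have $q\,\ord_E(b_i)\geq im$. Therefore $u(\phi b_i)\geq im\,\chi(Fu)$, and so $u(a)\geq m\,\chi(Fu)$, as required.

Put $A'=A-a_E\chi$. By $(\ref{Ram})$ and $(\ref{RChi})$, we have $A'(u)\leq qA'(Fu)$. Given $u$, choose $u_n$ with $F^nu_n=u$. Then
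\begin{equation*}
-a_E\,\chi(u)=-a_E\,\chi(u_n)\leq A'(u_n)\leq q^nA'(u)
\end{equation*}
for all $n$. Hence $A'\geq0$.

Fix a rational $t$ with $\max(0,a_E-1)<t<a_E$. The sets
\begin{equation*}
\{u\in\pi^{-1}(U)\mid A(u)\leq1,\ t\,u(\afr_{j!})\geq j!\}
\end{equation*}
are compact and nested. Their intersection is empty because $A'\geq0$, so one of them is empty. Thus $(U,\Delta+\afr_m^{t/m})$ is lc for some $m$, and $E$ has log discrepancy at most $a_E-t<1$ for it. On affine subsets of $U$, we may replace the ideal by a general $\QQ$-divisor. Near $N$, the pair $(X,\Delta+\frac{R}{q-1})$ is lc, and $E$ has log discrepancy $0$ for it. Applying Proposition~\ref{FinGen} on a finite open cover of $Z$, we find an $m$ with $\afr_{km}=\afr_m^k$ for all $k$.

Let $\mu:X'\to X$ be the blow-up of $\afr_m$. It is normal, since the powers of $\afr_m$ are integrally closed. The reduced preimage of $Z$ is the Proj of the sheaf of domains $\bigoplus_k\afr_{km}/\afr_{km+1}$, so it is the prime divisor $E$. Thus $\afr_m\Ocal_{X'}=\Ocal_{X'}(-mE)$ and $\chi(u)=u(E)$. The identity $\chi\circ F=\chi$ gives $\phi(\afr_m)\Ocal_{X'}=\Ocal_{X'}(-qmE)$. Hence $f$ lifts to $X'$, and the lift is $q$-polarized by $l\mu^*H-mE$ for large $l$.

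Define $\Delta'$ by $K_{X'}+\Delta'=\mu^*(K_X+\Delta)+a_EE$. It is effective and has coefficient $1$ along $E$. Its log discrepancy is $A'\geq0$. Its divisor $R_1$ is $\mu^*R-(q-1)a_EE$, which is effective by $(\ref{RChi})$. Its klt locus is equivariantly isomorphic to $U\setminus Z$, and so contains fewer exceptional points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{NormalThm}]
By Yoshikawa (\cite{Y2} Thm.~1.4), $X$ is valuatively log canonical, or pseudo-lc in the terminology of Hashizume. By the main theorem of \cite{Has}, there is then a small projective birational morphism $Y\to X$ such that $(Y,0)$ is lc and $K_Y$ is ample over $X$. We identify Weil divisors on all small models of $X$.

Let $Y_n$ be the normalization of $Y$ in the field extension $\phi^n$. Then $f^n$ lifts to a finite map $Y_n\to Y$. The natural birational morphism $Y_n\to X$ is small, and $D_n=q^{-n}f^{n*}K_X$ is ample on $Y_n$ over $X$.

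Define a seminorm on $\mathrm{Cl}(X)_\QQ$ by letting $\|D\|$ be the infimum of the rational $t>0$ for which both classes $tH\pm D$ are effective. The quotient $\Lambda$ by its null space is finite-dimensional, being a quotient of $N^1(\cdot)_\QQ$ of a resolution. The map $q^{-1}f^*$ is an isometry, since $f^*$ and $f_*$ preserve effectivity. So $\|D_n-K_X\|\to0$ along a subsequence.

\medskip

{\em Claim 3: No lc center of $Y$ lies in the support of $R_{f^n}$ on $Y$.}

\medskip

{\em Claim 4: For some $n\geq1$, the birational map $Y_n\dashrightarrow Y$ over $X$ is a morphism.}

\medskip

Granting these, normalized base change gives a tower $\cdots\to Y_{2n}\to Y_n\to Y$ of small morphisms over $X$. On each of these models a $\QQ$-Cartier divisor of seminorm zero is numerically trivial, so their Picard numbers are at most $\dim\Lambda$. Hence $Y_{(k+1)n}=Y_{kn}$ for some $k$, and $f^n$ lifts to an endomorphism of the lc variety $Y_{kn}$. The lift multiplies the nef and big class $H$ by $q^n$, so it is $q^n$-polarized (\cite{MZ1} Prop.~3.6). Apply Theorem~\ref{PairThm} to it with $\Delta=0$. The resulting log canonical divisor is $\QQ$-linearly trivial, so the pair descends crepantly to $X$. This proves the theorem.

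\medskip

{\em Proof of Claim 3:} Choose $r$ so that $rK_Y$ is Cartier and very ample over $X$. The pullbacks by $f^n$ of local $r$-canonical forms on $X$ generate a subsheaf $\bfr\cdot\Ocal_Y(rK_Y)$. The zero set of the ideal $\bfr$ contains $R_{f^n}$ and the indeterminacy locus of $f^n:Y\dashrightarrow Y$. The ramification formula takes the form
\begin{equation*}
A_Y(f^n_*u)=A_Y(u)+u(\bfr)/r.
\end{equation*}
So every lc center of $Y$ is the image of an lc center along which $\bfr$ does not vanish. By counting, $\bfr$ vanishes along no lc center.

\medskip

{\em Proof of Claim 4:} Call a Weil $\QQ$-divisor on $Y$ {\em admissible} if it is $\QQ$-Cartier at the generic point of every lc center. By Claim 3, $D_n$ is admissible. Let $(\widetilde Y,\widetilde E)$ be a $\QQ$-factorial dlt modification of $Y$. Its exceptional divisors dominate lc centers, so every admissible $D$ has a pullback $\widetilde D$. This operation is linear, and preserves effectivity and linear equivalence. Hence $\widetilde D_n\to\widetilde K_Y$ in $N^1(\widetilde Y)_\RR$ along our subsequence.

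Choose admissible divisors whose pullbacks form a basis of the span of all the classes $\widetilde D$. Add a large ample combination of $K_Y$ and $H$ to each of them and to each of their negatives. The resulting classes have effective representatives $G_i$ containing no lc center. For suitable $n$, then, $\widetilde D_n$ is numerically equivalent over $X$ to $b(\widetilde K_Y+\widetilde G)$, where $b>0$ and $G=\sum t_iG_i$ has arbitrarily small rational coefficients $t_i\geq0$.

Put $l=2dr+2$, and take the $t_i$ so small that $(\widetilde Y,\widetilde E+l\widetilde G)$ is dlt with no new lc centers. This pair is its own good minimal model over $Y\setminus\supp(G)$, and all its lc centers meet the preimage of that open set. By \cite{HX} Thm.~1.1, it therefore has a good minimal model over $Y$, and hence an lc model $Y'\to Y$. This morphism is an isomorphism outside $\supp(G)$, so it is small. The divisor $G$ is ample on $Y'$ over $Y$.

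By \cite{Fuj} Thm.~1.1, each $(K_{Y'}+lG)$-negative extremal ray over $X$ contains a curve $C$ with $(K_{Y'}+lG)\cdot C\geq-2d$. Such a curve is not contracted in $Y$, so $rK_{Y'}\cdot C\geq1$. Thus $(l-1)K_{Y'}+lG$ is nef over $X$. Since $K_{Y'}+\epsilon G$ is ample over $X$ for small $\epsilon>0$, so is $K_{Y'}+G$.

On a common resolution of $\widetilde Y$, $Y_n$, and $Y'$, let $P$ be the pullback of $D_n$ from $Y_n$, and let $P'$ be the pullback of $b(K_{Y'}+G)$. Then $P-P'$ is numerically equivalent over $X$ to an exceptional divisor. The negativity lemma, applied over $Y'$ and over $Y_n$, shows that this divisor is zero. So the morphisms to $Y_n$ and to $Y'$ contract the same curves, and $Y_n=Y'$.
\end{proof}

\end{document}
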